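\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Transcendence measures and differential equations]{Optimal transcendence measures for solutions of algebraic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Let $f_1,\dots,f_k$ be algebraically independent holomorphic
functions and $K=\{(f_1(z),\dots,f_k(z)):|z|\le1\}$. Let $E_n$ be the
best constant in the inequality $\|P\|_{\Delta^k}\le E_n\|P\|_K$ for
complex polynomials of degree $n$, where $\Delta^k$ is the unit
polydisk. We prove that $\log E_n=O(n^k\log n)$ whenever the $f_i$ are
among the components of a solution of a polynomial system of
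differential equations with algebraic coefficients and initial values.
Nothing else is assumed about the system. This is the exact order of
$\log E_n$ if the $f_i$ are meromorphic of finite order. In algebraic
families of solutions the estimate fails only on a set of Hausdorff
codimension at least two. For a typical entire curve of order $\rho$ we
show that $\log E_n\sim\frac{k-1}{\rho\,k!}\,n^k\log n$.
\end{abstract}

\maketitle

\section{Introduction}

A compact piece of a transcendental curve is pluripolar, and yet it
controls the polynomials of each fixed degree. The transcendence measure
of the curve records how fast this control is lost as the degree grows.

Let $\Delta$ be the closed unit disk, let $k\ge2$, and let $\cP_n$ be the
space of complex polynomials on $\C^k$ of degree at most $n$. Suppose
that $F=(f_1,\dots,f_k)$ is holomorphic near $\Delta$ and has
algebraically independent components. We put $K=F(\Delta)$ and
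$$E_n(F)=\sup\{\|P\|_{\Delta^k}:\;P\in\cP_n,\;\|P\|_K\le1\},\qquad
e_n(F)=\log E_n(F).$$
By the Bernstein--Walsh inequality,
\begin{equation}\label{e:BW}
|P(w)|\le\|P\|_{\Delta^k}\max\{1,|w_1|,\dots,|w_k|\}^n,\qquad P\in\cP_n,
\end{equation}
so a bound for $e_n$ estimates $P$ everywhere in terms of $\|P\|_K$. By
the two-constants theorem, replacing $\Delta$ with another disk on the
same curve changes $e_n$ at most by a bounded factor and a term $O(n)$.

Coman and Poletsky \cite{CP1,CP2} showed that for the graph of an entire
function of finite positive order $e_n$ has order $n^2\log n$ along a
subsequence, and for all $n$ under growth assumptions. In \cite{CP3} they
raised the problem of curves given by two arbitrary entire functions, and
solved it for $(e^z,e^{\alpha z})$ with $\alpha$ real. They found that
$e_n\sim\frac12n^2\log n$ if $\alpha$ is Diophantine, in particular if it
is an algebraic irrational. For some Liouville numbers $e_n$ is far
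larger, although the number of zeros of $P\circ F$ in $\Delta$ remains
$O(n^2)$ \cite{T}. Thus $e_n$ is an arithmetic quantity, which zero
estimates alone do not control. Their result was extended to several
exponentials \cite{KL} and to nonreal $\alpha$ \cite{KS}; see
\cite{BBL,Br} for related inequalities on other special classes of
curves.

The exponential curves are the simplest trajectories of polynomial vector
fields. For a field on $\C^m$ defined over $\overline{\mathbb Q}$ the
closest known results are the following. Binyamini \cite{B2} assumed that
the field has constructible orbits. He bounded polynomials from below on
a trajectory, and deduced that they have $O(n^{2m(m+1)}\log n)$ zeros on
a compact piece of it. Comte and Yomdin \cite{CY} obtained polynomial
zero bounds on graphs of solutions with rational initial values.
Recently, Binyamini and Salant \cite{BS} proved that
$-\log\|P\|_K\le C(n+h)^m$ on every Zariski dense trajectory. They assume
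that the field has the global D-property and that $P$ has integer (or
algebraic) coefficients, of logarithmic height $h$. Because of the
dependence on $h$, this gives no bound for $e_n$.

We prove that the estimate of \cite{CP3} for algebraic $\alpha$ holds for
all differential equations with algebraic data.

\begin{Theorem}\label{T:main}
Let $\xi:\C^m\to\C^m$ be a polynomial map with algebraic coefficients,
and let $y$ be a germ at $0$ such that $y'=\xi(y)$ and
$y(0)\in\overline{\mathbb Q}^{\,m}$. Suppose that $F=(y_1,\dots,y_k)$,
$2\le k\le m$, is holomorphic near $\Delta$ and has algebraically
independent components. Then there are constants $c,C>0$ such that
$$cn^k-Cn\le e_n(F)\le Cn^k\log n,\qquad n\ge2.$$
If the components of $F$ are meromorphic on $\C$, of order at most
$\rho\in(0,\infty)$, then
$$\frac{k-1}{\rho\,k!}\le\liminf_{n\to\infty}\frac{e_n(F)}{n^k\log n}
\le\limsup_{n\to\infty}\frac{e_n(F)}{n^k\log n}<\infty .$$
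\end{Theorem}

There is no hypothesis on the invariant subvarieties of $\xi$, and the
polynomials have arbitrary complex coefficients. The constant in the
upper bound is effective. The exponent is the number $k$ of functions,
and not the dimension $m$ of the system, so unknowns can be adjoined at
no cost. Hence the theorem applies whenever each $f_i$ satisfies an
equation $A(z,f,\dots,f^{(r)})=0$ over $\overline{\mathbb Q}$, with an
algebraic $r$-jet at $0$ at which $\partial A/\partial f^{(r)}\ne0$.
Indeed, it suffices to adjoin $z$, the derivatives, and the reciprocal of
$\partial A/\partial f^{(r)}$. In particular, $e_n$ has order exactly
$n^2\log n$ for any two algebraically independent entire functions of
finite order of this kind. An example is a basis of solutions of Airy's
equation with algebraic initial values.

The upper bound rests on an estimate that is valid for every curve. Let
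$N_n=\dim\cP_n$, write $F^\gamma=f_1^{\gamma_1}\cdots f_k^{\gamma_k}$, and
let
$$d_n(F)=-\frac1{2N_n}\log\det\left(\frac1{2\pi}\int_0^{2\pi}
F^\gamma(e^{it})\,\overline{F^{\gamma'}(e^{it})}\,dt\right)_{|\gamma|,|\gamma'|\le n}.$$

\begin{Theorem}\label{T:det}
If $F$ is holomorphic near $\Delta$ and has algebraically independent
components, then there is a constant $C$ such that
$$\tfrac12\,d_n(F)-Cn\le e_n(F)\le2^kd_{2n}(F)+Cn,\qquad n\ge1.$$
\end{Theorem}

Minors of the matrix of Taylor coefficients of the $F^\gamma$ were already
used in \cite{B2,CY}, in combination with multiplicity estimates. There
the smallest singular value is bounded by means of the whole determinant,
and with our input this would only give $e_n=O(n^{2k}\log n)$. The point
of Theorem \ref{T:det} is the division by $N_n$. It is possible because
the multiples of a polynomial that is small on $K$ are also small, and
they fill a fixed proportion of $\cP_{2n}$. Determinants formed from the
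multiples of small polynomials are familiar from elimination theory and
from criteria of Gelfond type \cite{LR}. The comparison of analytic and
arithmetic bounds for a determinant follows Laurent \cite{La}.

The method also works at a singular point of the equation, as soon as a
multiplicity estimate is available there. The next corollary shows that
both orders $n^k\log n$ and $n^k$ occur among classical functions.

\begin{Corollary}\label{C:sing}
(i) Let $f_1,\dots,f_{k-1}$ be E-functions that are algebraically
independent over $\C(z)$ and form a solution of a linear differential
system over $\C(z)$. For $F=(z,f_1,\dots,f_{k-1})$ we have
$e_n(F)\asymp n^k\log n$.

(ii) Let $\mathsf P,\mathsf Q,\mathsf R$ be Ramanujan's Eisenstein series
of weights $2,4,6$. For $F(z)=(q,\mathsf P(q),\mathsf Q(q),\mathsf R(q))$,
$q=z/2$, we have $e_n(F)\asymp n^4$.
\end{Corollary}

These three results are proved in Section \ref{S:Proofs}.

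\medskip

By \cite{CP3}, the upper bound in Theorem \ref{T:main} can fail for
transcendental data. In Section \ref{S:S} we consider an algebraic family
of equations and initial values, and the set $\cS$ of parameters for
which it fails. We prove that $\cS$ has Hausdorff codimension at least
two. We do not decide whether a given transcendental parameter lies in
$\cS$.

In Section \ref{S:typ} we return to arbitrary entire curves. No upper
bound holds for all of them, but the typical behavior can be found
exactly. For $\rho>0$ let $\mathcal B_\rho$ be the Banach space of entire
maps $F:\C\to\C^k$ with
$\|F\|_\rho=\max_i\sup_z|f_i(z)|e^{-|z|^\rho}<\infty$.

\begin{Theorem}\label{T:typ}
There are maps $G_j\in\mathcal B_\rho$, with
$\sum\|G_j\|_\rho<\infty$, that have the following property. Let
$\omega_j$ be independent random variables, uniformly distributed in
$\Delta$. For every $F\in\mathcal B_\rho$, almost surely the map
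$F_\omega=F+\sum\omega_jG_j$ has algebraically independent components and
$$\lim_{n\to\infty}\frac{e_n(F_\omega)}{n^k\log n}=\frac{k-1}{\rho\,k!}\,.$$
\end{Theorem}

In the language of \cite{HSY}, this asymptotic formula is prevalent in
$\mathcal B_\rho$. For $k=2$ and $\rho=1$ it says that a typical curve
behaves like a Diophantine exponential curve.

\section{Proof of Theorem \ref{T:main}}\label{S:Proofs}

The letter $C$ denotes constants that do not depend on $n$ or $P$ and may
change from line to line. We have $N_n=\binom{n+k}k\sim n^k/k!$ and
$N_{2n}\le2^kN_n$. We write
$$M(r)=\max\{1,\|f_1\|_{r\Delta},\dots,\|f_k\|_{r\Delta}\},\qquad
F^\gamma(z)=\sum_{j\ge0}c_{\gamma j}z^j .$$

Let $|P|$ be the Euclidean norm of the vector of coefficients of $P$, and
let $H^2$ be the Hardy space of the disk. Consider the operator
$$\Lambda_n:(\cP_n,|\cdot|)\to H^2,\qquad\Lambda_nP=P\circ F.$$
The determinant in the definition of $d_n$ is
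$\det\Lambda_n^*\Lambda_n$. So the product of the singular values of
$\Lambda_n$ is $\exp(-N_nd_n)$. For a set $J$ of $N_n$ nonnegative
integers let $D_J=\det(c_{\gamma j})_{|\gamma|\le n,\,j\in J}$. By the
Cauchy--Binet formula $\det\Lambda_n^*\Lambda_n=\sum_J|D_J|^2$, and hence
\begin{equation}\label{e:minor}
d_n(F)\le-N_n^{-1}\log|D_J|\quad\text{for every }J.
\end{equation}

Let $T_n$ be the largest order of vanishing at $0$ of the functions
$P\circ F$, $0\ne P\in\cP_n$. The matrix $(c_{\gamma j})$, $|\gamma|\le n$,
$j\le T_n$, has rank $N_n$. So $D_J\ne0$ for some $J\subset[0,T_n]$.

We recall the multiplicity estimates that we need. Let $\Pi(Q)$ and
$\Pi(\xi)$ be the Newton polytopes of a polynomial $Q$ and of a
polynomial vector field $\xi$ on $\C^m$. About $\Pi(\xi)$ we use only
that it lies in the cube $[-1,\deg\xi]^m$. Let
$\Sigma=\Pi(1+y_1+\dots+y_m)$.

\begin{Theorem}\label{T:Bin}\cite[Corollary 2]{B1}
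Let $p\in(\C^*)^m$ and $\xi(p)\ne0$. Suppose that
$(m-1)\Sigma\subset\Pi(Q)$ and that $Q$ does not vanish identically on the
trajectory of $\xi$ through $p$. Then the order of vanishing of $Q$ at $p$
along this trajectory is at most
$$2^{m+1}m!\,\operatorname{Vol}\big(\Pi(Q)+(m-1)\Pi(\xi)+\Sigma\big).$$
\end{Theorem}

\begin{Theorem}\label{T:Nes}\cite{N1,N2}, \cite[Chapter 10]{NP}
Let $g_1,\dots,g_r$ be holomorphic at $0$. Suppose either that they are
algebraically independent over $\C(z)$ and form a solution of a linear
differential system over $\C(z)$, or that
$(g_1,\dots,g_r)=(\mathsf P,\mathsf Q,\mathsf R)$. Then there is a
constant $C$ such that for every nonzero $A\in\C[z,x_1,\dots,x_r]$,
$$\operatorname{ord}_0A(z,g_1,\dots,g_r)\le C(\deg_zA+1)(\deg_xA+1)^r.$$
\end{Theorem}

\begin{Lemma}\label{L:mult}
Let $\xi$ be a polynomial map with complex coefficients and $y'=\xi(y)$.
If $F=(y_1,\dots,y_k)$ has algebraically independent components, then
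$T_n\le Cn^k$ for $n\ge1$, where $C$ depends only on $m$ and $\deg\xi$.
\end{Lemma}

\begin{proof}
Let $0\ne P\in\cP_n$ and $p=y(0)$. Since $y$ is not constant,
$\xi(p)\ne0$. After a generic translation of the coordinates we have
$p\in(\C^*)^m$, $1+p_1+\dots+p_m\ne0$ and $P(0)\ne0$. This preserves the
degrees of $\xi$ and $P$, and $P$ still depends only on $y_1,\dots,y_k$.

The polynomial $Q=P\cdot(1+y_1+\dots+y_m)^{m-1}$ vanishes along the
trajectory to the same order as $P$. As $0\in\Pi(P)$, the polytope
$\Pi(Q)=\Pi(P)+(m-1)\Sigma$ contains $(m-1)\Sigma$. So Theorem
\ref{T:Bin} applies. The polytope that appears there lies in a box with
$k$ sides of length $n+C$ and $m-k$ sides of length $C$.
\end{proof}

The following lemma is the main step.

\begin{Lemma}\label{L:key}
Let $F$ be as in Theorem \ref{T:det}, let $A=2^kM(1)$, and let
$n,l\ge0$. All singular values of $\Lambda_{n+l}$ are at most $A^{n+l}$,
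and the $N_l$ smallest ones are at most $A^{n+l}/E_n(F)$.
\end{Lemma}

\begin{proof}
Let $\mathcal M(Q)$ be the Mahler measure of $Q$, that is, the geometric
mean of its modulus on the unit torus. It is multiplicative, and by
\cite{M}
\begin{equation}\label{e:Mahler}
\mathcal M(Q)\le|Q|\le\|Q\|_{\Delta^k}\le2^{kl}\mathcal M(Q),\qquad Q\in\cP_l.
\end{equation}
Choose $P\in\cP_n$ with $\|P\|_K=1$ and $\|P\|_{\Delta^k}=E_n$. For
$Q\in\cP_l$, (\ref{e:BW}) and (\ref{e:Mahler}) give
\begin{align*}
\|\Lambda_{n+l}(PQ)\|_{H^2}\le\|Q\|_K
&\le\frac{M(1)^l}{E_n}\,\|P\|_{\Delta^k}\|Q\|_{\Delta^k}\\
&\le\frac{M(1)^l\,2^{k(n+l)}}{E_n}\,\mathcal M(PQ)\le\frac{A^{n+l}}{E_n}\,|PQ|.
\end{align*}
The subspace $P\cdot\cP_l\subset\cP_{n+l}$ has dimension $N_l$, so the
second assertion follows from the minimax principle. The first one is the
second applied to the pair $(0,n+l)$, since $E_0=1$.
\end{proof}

Next we turn to the arithmetic estimates. We allow parameters
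$a=(a_1,\dots,a_s)$, $s\ge0$, for use in Section \ref{S:S}. Let
$\K\subset\C$ be a number field of degree $g$. The {\em length} $L(Q)$ of
a polynomial is the sum of the moduli of its coefficients. We say that a
finite subset of $\K[a]$ has {\em size at most} $H$ if two conditions
hold. First, all conjugates of its elements have length at most $H$.
Second, there is a positive integer $b\le H$ whose products with all
their coefficients are algebraic integers.

\begin{Lemma}\label{L:Liou}
Let $D\not\equiv0$ be the determinant of an $N\times N$ matrix whose
entries form a subset of $\K[a]$ of size at most $H$. Then $D$ has a
coefficient of modulus at least $(NH^2)^{-gN}$.
\end{Lemma}

\begin{proof}
Let $\beta$ be a nonzero coefficient of $b^ND$. It is an algebraic
integer, and its conjugates have modulus at most $N!\,H^{2N}\le(NH^2)^N$.
Its norm has modulus at least $1$, so $|\beta|\ge(NH^2)^{-(g-1)N}$. It
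remains to divide by $b^N\le H^N$.
\end{proof}

We combine the case $s=0$ with (\ref{e:minor}). If the numbers
$c_{\gamma j}$, $|\gamma|\le n$, $j\le T_n$, form a subset of $\K$ of size
at most $H$, then
\begin{equation}\label{e:size}
d_n(F)\le g\log(N_nH^2).
\end{equation}

\begin{Lemma}\label{L:size}
Let $\xi:\C^m\to\C^m$ and $p:\C^s\to\C^m$ be polynomial maps with
coefficients in $\K$. Let $F_a=(y_1,\dots,y_k)$, where $y'=\xi(y)$ and
$y(0)=p(a)$. If $2\le n\le T$, then the Taylor coefficients
$c_{\gamma j}(a)$ of $F_a^\gamma$, $|\gamma|\le n$, $j\le T$, are
polynomials in $a$ of degree at most $CT$. They form a subset of $\K[a]$
of size at most $T^{CT}$. Here $C$ depends only on $\xi$ and $p$.
\end{Lemma}

\begin{proof}
We regard $\xi$ as the derivation $\sum\xi_i\,\partial/\partial y_i$, and
let $\delta\ge1$ bound the degrees of the $\xi_i$. Then
$$c_{\gamma j}(a)=\frac1{j!}\,(\xi^jy^\gamma)(p(a)),\qquad
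\deg\xi^jy^\gamma\le n+j\delta\le(\delta+1)T.$$
This gives the bound for the degrees. The length is submultiplicative,
and $L(\xi Q)\le C\,L(Q)\deg Q$. So $L(\xi^jy^\gamma)\le(CT)^T$. The
substitution $y=p(a)$ multiplies the length by at most $C^T$. The same
estimates hold for all conjugates. Finally, if $b_0$ is a common
denominator of the coefficients of $\xi$ and $p$, then we can take
$b=T!\,b_0^{(\delta+2)T}$.
\end{proof}

The lower bounds come from the argument of \cite[Proposition 1.3]{CP1},
which is also used in \cite{CP3,KL}.

\begin{Lemma}\label{L:lower}
If $F$ is as in Theorem \ref{T:det}, then $e_n(F)\ge cn^k-Cn$ with $c>0$.
If its components are meromorphic on $\C$ of order at most
$\rho\in(0,\infty)$, then
$$\liminf_{n\to\infty}\frac{e_n(F)}{n^k\log n}\ge\frac{k-1}{\rho\,k!}\,.$$
\end{Lemma}

\begin{proof}
There is $P\in\cP_n$ with $\|P\|_{\Delta^k}=1$ such that $P\circ F$
vanishes at $0$ to order at least $N_n-1$. Fix $R>1$ such that $F$ is
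holomorphic near $R\Delta$. By Schwarz's lemma and (\ref{e:BW}),
$\|P\|_K\le R^{1-N_n}M(R)^n$. This proves the first claim.

In the meromorphic case let $g_0$ be the canonical product formed with
the poles of all the $f_i$. It has no zeros in $\Delta$, and $g_0$ and
$g_i=g_0f_i$ are entire of order at most $\rho$. The function
$g_0^n\,P\circ F$ is entire, and by (\ref{e:BW}) its modulus is at most
$\max_{0\le i\le k}|g_i|^n$. For $\rho'>\rho$ and all $R\ge1$, Schwarz's
lemma now yields
$$e_n(F)\ge(N_n-1)\log R-CnR^{\rho'}.$$
We take $R=n^{(k-1)/\rho'}$, let $n\to\infty$, and then let
$\rho'\to\rho$.
\end{proof}

\noindent{\em Proof of Theorem \ref{T:det}.}
We multiply the singular values of $\Lambda_{2n}$ and use Lemma
\ref{L:key} with $l=n$. This gives
$$\exp(-N_{2n}d_{2n})\le A^{2nN_{2n}}E_n^{-N_n}.$$
Since $e_n\ge0$ and $N_n\ge2^{-k}N_{2n}$, we obtain
$$e_n\le2^k(d_{2n}+2n\log A).$$

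The smallest singular value of $\Lambda_n$ is at most the geometric mean
$e^{-d_n}$ of all of them. So there is $P\in\cP_n$ with $|P|=1$ such that
the Taylor coefficients $c_j$ of $P\circ F$ satisfy $|c_j|\le e^{-d_n}$.
Fix $R>1$ such that $F$ is holomorphic near $R\Delta$. By Cauchy's
estimates we also have $|c_j|\le(2^kM(R))^nR^{-j}$. We take the geometric
mean of the two bounds and sum over $j$. This gives
$\|P\|_K\le\exp(Cn-d_n/2)$. As $\|P\|_{\Delta^k}\ge1$, the lower bound
follows. \qed

\medskip

\noindent{\em Proof of Theorem \ref{T:main}.}
Let $\K$ contain the coefficients of $\xi$ and the coordinates of $y(0)$,
and let $n\ge2$. By Lemma \ref{L:mult} there is an integer $T$ with
$\max\{n,T_n\}\le T\le Cn^k$. Lemma \ref{L:size} with $s=0$ and
(\ref{e:size}) show that
$$d_n(F)\le g\log\big(N_nT^{2CT}\big)\le Cn^k\log n .$$
The upper bound now follows from Theorem \ref{T:det}. The lower bounds
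are given by Lemma \ref{L:lower}. \qed

\medskip

\noindent{\em Proof of Corollary \ref{C:sing}.}
In both cases $T_n\le Cn^k$ by Theorem \ref{T:Nes}, and the lower bounds
follow from Lemma \ref{L:lower}. By Theorem \ref{T:det} and
(\ref{e:size}) it remains to estimate the size $H$ of the numbers
$c_{\gamma j}$, $|\gamma|\le n$, $j\le T=T_n$.

$(i)$ We use the usual strict definition of E-functions. Thus each
component of $F$ has the form $\sum u_jz^j/j!$, where the $u_j$ lie in a
fixed number field and their conjugates have modulus at most $C^{j+1}$.
The numbers $u_0,\dots,u_j$ of all the components have a common
denominator $b_j\le C^{j+1}$. In particular, $F$ is entire of order at
most $1$, and the conjugates of $c_{\gamma j}$ have modulus at most
$C^n(Cn)^j/j!\le C^ne^{Cn}$.

The number $j!\,c_{\gamma j}$ is an integer combination of products of at
most $n$ coefficients $u_{j_1},u_{j_2},\dots$ of the components, where
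$j_1\ge j_2\ge\dots$ and $\sum j_i=j$. Then $j_i\le T/i$. So
$$T!\prod_{i=1}^nb_{[T/i]}\le T!\,C^{\,n+T(1+\log n)}$$
is a common denominator. Hence $\log H=O(n^k\log n)$.

$(ii)$ The series $\mathsf P,\mathsf Q,\mathsf R$ have integer
coefficients and converge for $|q|<1$. So $2^Tc_{\gamma j}\in\mathbb Z$
and $|c_{\gamma j}|\le M(1)^n$. Hence $\log H=O(n^4)$. \qed

\section{The set $\cS$}\label{S:S}

Let $\xi$, $p$ and $F_a$ be as in Lemma \ref{L:size}, with $s\ge1$.
Coefficients of the equation can be treated as unknowns with derivative
zero. So this setting includes the curves $(e^z,e^{az})$, as well as the
family of all trajectories of all polynomial vector fields of a given
degree. For each $a$ we choose $r_a\in(0,1]$ such that $F_a$ is
holomorphic near $r_a\Delta$, and we let $e_n(a)$ be the value of $e_n$
for the map $z\mapsto F_a(r_az)$. It is infinite for large $n$ if the
components of $F_a$ are algebraically dependent. The set
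$$\cS=\left\{a\in\C^s:\;\limsup_{n\to\infty}\frac{e_n(a)}{n^k\log n}=\infty\right\}$$
does not depend on the choice of $r_a$. Fix $\tau>1$ and let
$\mathcal H^h$ be the Hausdorff measure with gauge function
$$h(r)=r^{2s-2}\left(\log\frac1r\right)^{-\tau}.$$

\begin{Theorem}\label{T:S}
If the components of $F_a$ are algebraically independent for at least one
$a\in\C^s$, then $\mathcal H^h(\cS)=0$. In particular, the Hausdorff
dimension of $\cS$ is at most $2s-2$.
\end{Theorem}

For the curves $(e^z,e^{a_1z})$ the set $\cS$ contains the hyperplanes
$a_1\in\mathbb Q$, so the bound $2s-2$ is attained. For $s=1$ the
exceptional set has dimension zero, like the set of Liouville numbers
found in \cite{CP3}. The proof uses a version of Cartan's lemma.

\begin{Lemma}\label{L:Cartan}
Let $R>0$ and $\ell\ge4$, and let $D\not\equiv0$ be a polynomial on
$\C^s$ of degree at most $d$, where $d\ge1$. Then
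$$|D(a)|\ge e^{-Cd\ell}\,\|D\|_{\Delta^s}$$
for all $a$ in the ball $B(0,R)$ outside a countable union of balls of
radii $r_i\le5e^{-\ell}$, with $\sum h(r_i)\le C\ell^{-\tau}$. Here $C$
depends only on $s$, $R$ and $\tau$.
\end{Lemma}

\begin{proof}
We may assume that $\|D\|_{\Delta^s}=1$. Let $u=d^{-1}\log|D|$, and let
$U(a,r)$ be the mean of $u$ over the sphere $\partial B(a,r)$. If $\mu$
is the suitably normalized Riesz measure of $u$, then Jensen's formula
reads
$$U(a,t)-u(a)=\int_0^t\nu(a,r)\,\frac{dr}r\,,\qquad
\nu(a,r)=r^{2-2s}\mu(B(a,r)).$$
The function $U(a,r)$ is convex in $\log r$, and it is at most
$\log r+O(1)$ as $r\to\infty$. Hence $\nu\le1$.

Let $a\in B(0,R)$ and let $S$ be the maximum of $u$ on
$\overline B(a,1)$. By the Bernstein--Walsh inequality for a ball,
$u(x)\le S+\log^+|x-a|$ on $\C^s$. So $S\ge-C$. Moreover, the subharmonic
function $u-S-\log2$ is nonpositive on $\overline B(a,2)$, and it equals
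$-\log2$ at a point of $\overline B(a,1)$. The Poisson kernel of $B(a,2)$
at this point is bounded below by a positive constant. Therefore
$U(a,2)\ge S-C$, and $U(a,1)\ge U(a,2)-\log2\ge-C$.

Suppose that $\nu(a,r)\le\ell^\tau(\log(1/r))^{-\tau}$ for all
$r\le e^{-\ell}$. Then
$$u(a)\ge-C-\ell-\frac\ell{\tau-1}\,,$$
which is the desired estimate. Every other point $a\in B(0,R)$ is the
center of a ball of radius $r\le e^{-\ell}$ with
$\mu(B(a,r))>\ell^\tau h(r)$. By Vitali's lemma we can select disjoint
balls of this kind whose fivefold enlargements cover all these points.
The selected balls have total measure at most
$\mu(B(0,R+1))\le(R+1)^{2s-2}$. Since $h(5r)\le Ch(r)$ for $r\le e^{-4}$,
the lemma follows.
\end{proof}

\noindent{\em Proof of Theorem \ref{T:S}.}
We apply Lemma \ref{L:mult} at a parameter for which the components are
algebraically independent. For each $n\ge2$ this gives a set
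$J\subset[0,Cn^k]$ such that the polynomial
$$D_n(a)=\det\big(c_{\gamma j}(a)\big)_{|\gamma|\le n,\,j\in J}$$
is not identically zero. By Lemmas \ref{L:Liou} and \ref{L:size},
$$\deg D_n\le Cn^{2k},\qquad\|D_n\|_{\Delta^s}\ge\exp(-Cn^{2k}\log n).$$

Fix $R>0$. For $n=2^i$, $i\ge6$, let $X_i$ be the union of the balls
given by Lemma \ref{L:Cartan} for $D=D_n$ and $\ell=\log n$. Since
$\sum i^{-\tau}<\infty$, the set $X=\limsup X_i$ satisfies
$\mathcal H^h(X)=0$.

Let $a\in B(0,R)\setminus X$. For all large $n=2^i$ we have
$|D_n(a)|\ge\exp(-Cn^{2k}\log n)$. In particular, the components of $F_a$
are algebraically independent. Replacing $F_a(z)$ by $F_a(r_az)$
multiplies the minor by $\prod_{j\in J}r_a^j\ge r_a^{Cn^{2k}}$. So
(\ref{e:minor}) and Theorem \ref{T:det} give $e_n(a)=O(n^k\log n)$ when
$n$ is a power of $2$. As $e_n(a)$ increases with $n$, the same holds for
all $n$. Thus $\cS\cap B(0,R)\subset X$, and $R$ was arbitrary. \qed

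\section{Typical entire curves}\label{S:typ}

The constant $2^k$ in Theorem \ref{T:det} comes from the choice $l=n$ in
Lemma \ref{L:key}. When a minor is nearly as large as Schwarz's lemma
allows, we can take $l$ much smaller than $n$, and then the constant is
not lost.

\medskip

\noindent{\em Proof of Theorem \ref{T:typ}.}
For a map $F$ let $W_n(F)$ be the minor $D_J$ with $J=\{0,\dots,N_n-1\}$.
It is a homogeneous polynomial in the Taylor coefficients of $F$, of
degree $\kappa_n=\sum_{|\gamma|\le n}|\gamma|\le nN_n$.

We first construct the maps $G_n$, $n\ge1$. Choose $B>0$ such that
$\log(1+x)\le x^\rho+B$ for $x\ge0$. Let
$$v_i=(n+1)^{i-1},\quad1\le i\le k,\qquad R_n=v_k^{1/\rho}=(n+1)^{(k-1)/\rho},$$
$$G_n(z)=e^{-(B+1)v_k}\big((1+z/R_n)^{v_1},\dots,(1+z/R_n)^{v_k}\big).$$
Since $v_k\log(1+r/R_n)\le r^\rho+Bv_k$, we have
$\|G_n\|_\rho\le e^{-v_k}\le e^{-n}$. Moreover,
$$W_n(G_n)=e^{-(B+1)v_k\kappa_n}\,R_n^{-\binom{N_n}2}
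\det\left(\binom{\gamma\cdot v}j\right)_{|\gamma|\le n,\;0\le j<N_n}.$$
The last determinant is an integer. It is a nonzero multiple of the
Vandermonde determinant of the numbers $\gamma\cdot v$, which are
distinct. So its modulus is at least $1$. As $v_k\kappa_n\le CN_n^2$, we
obtain
$$\log|W_n(G_n)|\ge-\binom{N_n}2\log R_n-CN_n^2.$$

Fix $F\in\mathcal B_\rho$. If all $\omega_j$ with $j\ne n$ are fixed,
then $W_n(F_\omega)$ is a polynomial in $\omega_n$ of degree $\kappa_n$,
with leading coefficient $W_n(G_n)$. The probability that $\omega_n$ lies
within $e^{-n}$ of one of its roots is at most $\kappa_ne^{-2n}$. By the
Borel--Cantelli lemma, almost surely
$|W_n(F_\omega)|\ge e^{-n\kappa_n}|W_n(G_n)|$ for all large $n$. We fix
such an $\omega$. Since $k\ge2$, we have $n\kappa_n\le CN_n^2$. So for
large $n$
\begin{equation}\label{e:W}
\log|W_n(F_\omega)|\ge-\binom{N_n}2\log R_n-CN_n^2 .
\end{equation}
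In particular, the components of $F_\omega$ are algebraically
independent. From now on all the notation refers to $F_\omega$.

Let $0<\varepsilon<1$, $l=[\varepsilon n]$, $N=N_{n+l}$ and $R=R_{n+l}$.
Let $\sigma_0\ge\dots\ge\sigma_{N-1}$ be the singular values of
$\Lambda_{n+l}$. The polynomials $Q\in\cP_{n+l}$ such that
$Q\circ F_\omega$ vanishes at $0$ to order at least $j$ form a subspace
of codimension at most $j$. On this subspace, by Schwarz's lemma,
(\ref{e:BW}) and (\ref{e:Mahler}),
$$\|Q\|_K\le R^{-j}\big(2^kM(R)\big)^{n+l}|Q|\le R^{-j}e^{CN}|Q|.$$
Here we used that $\log M(R)\le R^\rho+C$. Hence
$\sigma_j\le R^{-j}e^{CN}$. We use this bound for $j<N-N_l$, and Lemma
\ref{L:key} for the remaining $N_l$ singular values. With
(\ref{e:minor}) this gives
$$\log|W_{n+l}(F_\omega)|\le\sum_j\log\sigma_j\le
-\binom{N-N_l}2\log R-N_l\,e_n+CN^2 .$$
We compare this with (\ref{e:W}) and note that
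$\binom N2-\binom{N-N_l}2\le NN_l$. It follows that for large $n$
$$e_n\le N\log R+CN^2/N_l .$$
For fixed $\varepsilon$ the last term is $O(n^k)$. Therefore
$$\limsup_{n\to\infty}\frac{e_n(F_\omega)}{n^k\log n}\le(1+\varepsilon)^k\,\frac{k-1}{\rho\,k!}\,.$$
We let $\varepsilon\to0$. The matching lower bound is given by Lemma
\ref{L:lower}. \qed

\medskip

\noindent{\bf Remark.} The estimate of \cite{CP2} along a subsequence
does not extend from graphs to all entire curves of finite positive
order. Let $0<b_j\le\exp(-e^j)$ and $b_{j+1}\le b_j/6$, and put
$$F(z)=\Big(e^z,\;\sum_{j\ge0}b_je^{jz}\Big).$$
Both components have order $1$. They are algebraically independent,
because $\sum b_jw^j$ is a transcendental entire function. The polynomial
$P=w_2-\sum_{j\le n}b_jw_1^j$ satisfies $\|P\|_{\Delta^2}\ge1$ and
$\|P\|_K\le2b_{n+1}e^{n+1}$. So $e_n(F)\ge\log(1/b_{n+1})-n-2$ for every
$n\ge1$, and this can exceed any prescribed sequence.

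\end{document}
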